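\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Pq}{\mathbf P^\eta}
\newcommand{\arm}{\mathbf A}
\newcommand{\un}{\mathbf 1}
\newcommand{\cross}{\mathrm{Cross}}
\newcommand{\dense}{\mathrm{Dense}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Four}{\mathrm{Four}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\epsilon}

\title{Sharp scaling relations for Voronoi percolation}
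\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the percolation function and the correlation length of planar Voronoi percolation are asymptotic to constant multiples of $(p-1/2)^{5/36}$ and $(p-1/2)^{-4/3}$, with polynomially small relative errors. We obtain the same precision for the critical one-arm and four-arm probabilities. The two ratios that are bounded in Vanneuville's annealed scaling relations therefore converge. We also prove that, in almost every environment, the quenched percolation function follows the same power law, with a positive random amplitude. The power laws use as input the recent results of OpenAI on Cardy's formula and universality for this model. The main step is to show that, below the correlation length, a change in the intensity of the Poisson process can be compensated by a change in $p$, up to an error that is integrable over the plane.
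\end{abstract}

\tableofcontents

\section{The model and the main results}

\subsection{Percolation on planar lattices}

Kesten's scaling relations \cite{Kes87} express the near-critical quantities of planar Bernoulli percolation, up to bounded factors, in terms of critical arm probabilities. On the triangular lattice, Smirnov's theorem \cite{Smi} and the computation of the arm exponents \cite{LSW02,SW} then give
\[
\theta(p)=(p-1/2)^{5/36+o(1)},\qquad L(p)=(p-1/2)^{-4/3+o(1)}.
\]
These estimates leave room for logarithmic or oscillating corrections. Du, Gao, Li and Zhuang \cite{DGLZ} have ruled out such corrections for critical half-plane and polychromatic arm probabilities. We are not aware of a corresponding result for the one-arm probability in the plane or for $\theta$. In this paper we prove one for Voronoi percolation, where a dilation of space is the same thing as a change of intensity.

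\subsection{Planar Voronoi percolation: scaling relations and universality}

\paragraph{A. The model.} Let $\eta$ be a Poisson process of intensity $1$ in $\R^2$. Color its Voronoi cells independently, black with probability $p$ and white otherwise, and call $\omega$ the colored process. Its law is $\Pro_p$ (annealed) and its conditional law given $\eta$ is $\Pq_p$ (quenched). The critical point is $1/2$ \cite{BR}. Throughout, $p\in[1/2,3/4]$ and
\[
t=p-1/2 .
\]
Let $B_R=[-R,R]^2$, and let $\lr$ denote connection by a black path. We set
\[
\theta^{an}_R(p)=\Pro_p[0\lr\partial B_R],\qquad \theta^\eta_R(p)=\Pq_p[0\lr\partial B_R].
\]
The limits as $R\to\infty$ are the percolation functions $\theta^{an}(p)$ and $\theta^\eta(p)$. Let $\arm_j(r,R)$ be the event that $j$ disjoint paths of alternating colors join $\partial B_r$ to $\partial B_R$ (for odd $j$, the extra path is black). We write $\alpha_j(r,R)=\Pro_{1/2}[\arm_j(r,R)]$ and $\alpha_j(R)=\alpha_j(1,R)$. Let $\cross(a,b)$ be the event that $[-a,a]\times[-b,b]$ has a black crossing from left to right. As in \cite{V1}, we fix a sufficiently small $\eps_0>0$ and define the annealed correlation length by
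\[
\Phi(p,R)=\Pro_p[\cross(2R,R)],\qquad L^{an}(p)=\inf\{R\ge1:\Phi(p,R)\ge1-\eps_0\}.
\]
In particular $\Phi(1/2,R)<1-2\eps_0$ for every $R\geq1$, and $L^{an}(1/2)=\infty$.

\paragraph{B. Scaling relations up to constants.} Building on the box-crossing estimates of Tassion \cite{Tas} and of Ahlberg, Griffiths, Morris and Tassion \cite{AGMT}, Vanneuville proved the following.

\begin{thm}[Theorem 1.11 of \cite{V1}]\label{t.V}
For $p\in(1/2,3/4]$, the quantities
\begin{equation}\label{e.ratios}
\frac{\theta^{an}(p)}{\alpha_1(L^{an}(p))}\qquad\text{and}\qquad t\,L^{an}(p)^2\,\alpha_4(L^{an}(p))
\end{equation}
are bounded away from $0$ and $\infty$.
\end{thm}

\paragraph{C. Universality.} Three recent preprints of OpenAI concern the scaling limit of the model. The first \cite{O1} proves Cardy's formula for annealed crossing probabilities. The other two deduce the next theorem from it. Let $N(R)$ be the expected number of cells whose color is pivotal, at $p=1/2$, for crossing a square of side $R$. A quad is a topological rectangle with two distinguished opposite sides. In the monotone coupling of all the parameters, let $\tau_R(Q)$ be the least $\lambda$ such that the quad $RQ$ is crossed at parameter $1/2+\lambda/N(R)$.

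\begin{thm}[\cite{O1,O2,O3}]\label{t.O}
\textup{(i)} For rational polygonal quads $Q_1,\dots,Q_k$, the conditional law of $(\tau_R(Q_i))_{i\le k}$ given $\eta$ converges in probability as $R\to\infty$. Its limit is the limiting law of the analogous vector on the triangular lattice.

\textup{(ii)} $R^{-3/4}N(R)$ converges to a positive constant.
\end{thm}

With Theorem~\ref{t.V} and standard arguments, this leads to $\theta^{an}(p)=t^{5/36+o(1)}$, and to the convergence of $t^{4/3}L^{an}(p)$ without a rate.

\subsection{The main result: pure power laws}

\begin{thm}\label{t.main}
There exist positive constants $\eps,C_\theta,C_L,a_0,a_1,a_4$ such that, as $p\downarrow1/2$,
\begin{align}
\theta^{an}(p)&=C_\theta\,t^{5/36}\,(1+O(t^\eps)),\label{e.theta}\\
L^{an}(p)&=C_L\,t^{-4/3}\,(1+O(t^\eps)),\label{e.L}
\end{align}
and, as $R\to\infty$,
\begin{gather}
\theta_R^{an}(1/2)=a_0R^{-5/48}(1+O(R^{-\eps})),\qquad \alpha_1(R)=a_1R^{-5/48}(1+O(R^{-\eps})),\label{e.one}\\
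\alpha_4(R)=a_4R^{-5/4}(1+O(R^{-\eps})).\label{e.four}
\end{gather}
In particular, the two quantities in \eqref{e.ratios} converge at a polynomial rate, to $C_\theta C_L^{5/48}/a_1$ and $a_4C_L^{3/4}$ respectively.
\end{thm}

The estimate \eqref{e.four} is a close relative of Theorem~\ref{t.O}(ii). The main novelties are \eqref{e.theta}, \eqref{e.one} and the rate in \eqref{e.L}. We do not compute the amplitudes, and $\eps$ is not explicit.

\subsection{Quenched results}

Subsection 1.5 of \cite{V1} points out that quenched scaling relations seem much harder than annealed ones, because the quenched measure is not translation invariant. In \cite{V2}, Vanneuville proves that the second moment of a critical quenched arm probability is comparable to the square of its mean. We obtain almost sure limits. In the next two statements, the constants in $O(\cdot)$ depend on $\eta$.

\begin{thm}\label{t.quenched}
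There exist $\eps>0$ and a random variable $W=W(\eta)$, almost surely positive, with mean $1$ and finite variance, such that almost surely
\[
\frac{\theta^\eta(p)}{\theta^{an}(p)}=W+O(t^\eps)\quad(p\downarrow1/2),\qquad
\frac{\theta^\eta_R(1/2)}{\theta_R^{an}(1/2)}=W+O(R^{-\eps})\quad(R\to\infty).
\]
\end{thm}

We define the quenched correlation length by a supremum, since a small rectangle may be easy to cross in an atypical environment:
\[
L^\eta(p)=\sup\{R\ge1:\Pq_p[\cross(2R,R)]<1-\eps_0\}.
\]

\begin{cor}[Quenched scaling relations]\label{c.quenched}
There exists $\eps>0$ such that, almost surely, as $p\downarrow1/2$,
\begin{gather*}
\theta^\eta(p)=W\,C_\theta\,t^{5/36}(1+O(t^\eps)),\qquad L^\eta(p)=C_L\,t^{-4/3}(1+O(t^\eps)),\\
\frac{\theta^\eta(p)}{\theta^\eta_{L^\eta(p)}(1/2)}\longrightarrow\frac{C_\theta C_L^{5/48}}{a_0},\qquad t\,L^\eta(p)^2\alpha_4(L^\eta(p))\longrightarrow a_4C_L^{3/4}.
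\end{gather*}
\end{cor}

The four-arm probability in the last relation is the annealed one; we do not study its quenched version. Theorem~\ref{t.main} and Corollary~\ref{c.quenched} rely on the preprints \cite{O1,O2,O3}, through Theorem~\ref{t.O} only. Theorem~\ref{t.quenched} does not use them.

\section{Strategy and organization of the paper}

\subsection{Some notations}

We write $L=L^{an}$. The open disc of center $x$ and radius $r$ is $\D_r(x)$, and $\D_r=\D_r(0)$. The constants $c,C>0$ may change from line to line and do not depend on $p$. Arms are \emph{disjoint} if they use different cells. All vertices of our tilings have degree three, so black and white paths do not cross. An arm event whose inner radius exceeds its outer radius is the sure event.

Let $\dense(r)$ be the event that every point of $\partial\D_{3r/2}$ is within distance $r/10$ of $\eta$. It depends only on $\eta\cap(\D_{2r}\setminus\D_r)$, and fails with probability at most $Ce^{-cr^2}$. On this event, by convexity of the cells, the coloring outside $\D_{3r/2}$ does not depend on $\omega\cap\D_r$, and the coloring inside $\D_{3r/2}$ does not depend on $\omega\setminus\D_{2r}$.

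At scale $R$, we call a quantity \emph{negligible} if it decays faster than every power of $R$. Events determined by the colorings of subsets of $B_{CR}$ at mutual distance at least $c\log R$ are independent up to a negligible error.

\subsection{Known estimates}\label{ss.known}

We use the following results of \cite{V1}.

\paragraph{Arm events.} The probability $\alpha_j(r,R)$ is bounded above and below by constants times positive powers of $r/R$, and $\alpha_j(r_1,r_3)\asymp\alpha_j(r_1,r_2)\alpha_j(r_2,r_3)$ (quasi-multiplicativity). The five-arm probability and the half-plane three-arm probability are of order $(r/R)^2$. The event $\arm_j(r,R)$ is contained in an event of comparable probability that depends only on $\omega\cap(B_R\setminus B_r)$. All this holds under $\Pro_p$, with comparable probabilities, if $R\le L(p)$. See (1.1), Propositions 1.6, 1.10, 2.4, 2.7 and Subsection 5.2 there.

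\paragraph{Quenched estimates.} Fix a shape of rectangle and $\gamma>0$. At scale $R$, the quenched crossing probability has variance at most $CR^{-c}$. If $R\le L(p)$, it belongs to $[c_\gamma,1-c_\gamma]$ with probability at least $1-R^{-\gamma}$. With probability at least $1-C_\gamma R^{-\gamma}$, the $\Pq_{1/2}$-probability that a white path joins a cell centered in a given unit square to distance $R$ is at most $R^{-c_\gamma}$. See Theorem 1.4, Proposition 5.3 and (B.3) there, which are based on \cite{AGMT}.

By the Harris inequality, it follows that the quenched probability of a monochromatic arm from scale $r$ to scale $R\le L(p)$ is at most $C(r/R)^c$, outside an event of probability $C/r$. Reimer's inequality under $\Pq_p$ and the five-arm estimate then give $c_1\in(0,1/4)$ such that
\begin{equation}\label{e.six}
\Pro_p[\text{six disjoint arms from scale $r$ to scale $R$}]\le C(r/R)^{2+c_1}+C/r
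\end{equation}
for the color sequences $BWBWBW$ and $BBWBBW$. The same bound holds on the critical triangular lattice \cite{Nol}.

\paragraph{Near-critical estimates.} We have $ct^C\le\theta^{an}(p)\le Ct^c$, and $\partial_p\Phi(p,R)\asymp R^2\alpha_4(R)$ for $1\le R\le L(p)$; see (1.5) and Lemma 6.1 there. The Peierls argument in the proof of Lemma 6.2 there shows that, for $R\ge L(p)$,
\begin{equation}\label{e.peierls}
\Pro_p[\text{a white path of diameter at least $R$ meets }B_{10R}]\le Ce^{-cR/L(p)}.
\end{equation}

\paragraph{Revealment.} Suppose that an algorithm determines an increasing event of finitely many independent bits of parameter $p$, and queries each bit of a set $I$ with probability at most $\delta$. Then
\begin{equation}\label{e.reveal}
\sum_{i\in I}\mathbf P[i\text{ is pivotal}]^2\le C\delta .
\end{equation}
This is Corollary A.4 there, a form of the theorem of Schramm and Steif \cite{SSt}.

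\paragraph{Consequences of Theorem~\ref{t.O}.} Since $N(R)\asymp R^2\alpha_4(R)$ \cite[Sections 4 and 6]{V1}, Theorem~\ref{t.O}(ii) gives
\begin{equation}\label{e.orders}
\alpha_4(r,R)\asymp(r/R)^{5/4},\qquad L(p)\asymp t^{-4/3},\qquad \partial_p\Phi(p,R)\asymp R^{3/4}\quad(1\le R\le L(p)).
\end{equation}
On the triangular lattice the limiting thresholds have no atom at $0$ (see \cite{GPS18}). So Theorem~\ref{t.O}(i) gives:
\begin{itemize}
\item[(U)] If $r\to\infty$ and $r/L(p)\to0$, the joint law under $\Pq_p$ of the crossing events of $rQ_1,\dots,rQ_k$ converges in probability to the scaling limit of the corresponding law for \emph{critical} percolation on the triangular lattice.
\end{itemize}

\subsection{Adding one point}

Let $A$ be one of the events $\{0\lr\partial B_R\}$, $\arm_4(a,R)$ with $a\in[1,2]$, or $\cross(2R,R)$. Its \emph{domain} is the interior of $B_R\setminus\{0\}$, of $B_R\setminus B_a$, or of the rectangle. Let $\omega^{x,b}$ and $\omega^{x,w}$ be obtained by adding a black or a white point at $x$, and set
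\begin{align*}
\mu_x(A)&=p\,\Pro_p[\omega^{x,b}\in A]+(1-p)\,\Pro_p[\omega^{x,w}\in A]-\Pro_p[A],\\
\nu_x(A)&=\Pro_p[\omega^{x,b}\in A]-\Pro_p[\omega^{x,w}\in A].
\end{align*}
Both are $O(e^{-cd^2})$ at distance $d$ from the domain. Dilating $A$ by a factor $s$ amounts to multiplying the intensity by $s^2$. The Margulis--Russo and Mecke formulas \cite[Chapters 4 and 19]{LP}, applied in a large box which then increases to the plane, give
\begin{equation}\label{e.russo}
\frac{d}{ds}\Big|_{s=1}\Pro_p[sA]=2\int\mu_x(A)\,dx,\quad
\partial_p\Pro_p[A]=\int\nu_x(A)\,dx,\quad
\int_{\D_\rho}\mu_x(A)\,dx=\E_p[n_\rho\un_A],
\end{equation}
where $n_\rho=|\eta\cap\D_\rho|-\pi\rho^2$. By dominated convergence, $\Pro_p[sA]$ is $C^1$ in $(p,s)$.

Let $\Piv_{x,r}(A)$ be the event that recoloring the disc $\D_r(x)$ can change $\un_A$. Using $\dense(r)$ around $x$, we see that for every $x$ and $r\ge1$,
\begin{equation}\label{e.trivial}
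|\mu_x(A)|+|\nu_x(A)|\le2\,\Pro_p[\Piv_{x,3r}(A)]+Ce^{-cr^2}.
\end{equation}
Here is our main estimate. What matters is that the exponent in \eqref{e.key} is larger than $2$.

\begin{prop}\label{p.key}
There is a bounded function $\beta$ on $[1/2,3/4]$, with $\beta(1/2)=0$, such that the following holds. If $1\le r\le L(p)$ and $\D_{3r}(x)$ is contained in the domain of $A$, then
\begin{align}
|2\mu_x(A)-\beta(p)\nu_x(A)|&\le Cr^{-2-c}\,\Pro_p[\Piv_{x,3r}(A)]+Ce^{-cr^2},\label{e.key}\\
|\nu_x(A)|&\le Cr^{-5/4}\,\Pro_p[\Piv_{x,3r}(A)]+Ce^{-cr^2}.\label{e.keynu}
\end{align}
\end{prop}

The same proof gives a mixing estimate for the four-arm event.

\begin{prop}\label{p.mix}
Let $a\in[1,2]$ and $\rho\ge10$, and let $f$ be a function of $\eta\cap\D_\rho$ with $\E[f^2]\le1$. There is a number $k(f,a)$ such that, for every $R\ge\rho$,
\[
\big|\E_{1/2}[f\un_{\arm_4(a,R)}]-k(f,a)\,\alpha_4(R)\big|\le C(\rho/R)^{3/2}.
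\]
\end{prop}

\subsection{Some ideas of proof}

Section~\ref{s.quenched} proves Theorem~\ref{t.quenched}. It combines the variance method of \cite{AGMT} with a monotone coupling of one-arm measures. Such couplings go back to Kesten's incipient infinite cluster \cite{Kes86}; the form we use appears in \cite{GPS13,Cam}.

Section~\ref{s.main} deduces Theorem~\ref{t.main} from Propositions~\ref{p.key} and~\ref{p.mix}. By \eqref{e.russo} and \eqref{e.key}, the vector field $R\partial_R-\beta(p)\partial_p$ almost annihilates crossing probabilities, as in the Callan--Symanzik equation of physics. For the one-arm event, only the points added near the origin contribute, and Section~\ref{s.quenched} shows that their contribution converges. Hence $\theta^{an}$ is a pure power of $L$. To show that $L$ is a pure power of $t$, we linearize the flow at $p=1/2$, as in Koenigs' theorem.

The proofs of Propositions~\ref{p.key} and~\ref{p.mix} are postponed to Sections~\ref{s.annulus} and~\ref{s.transfer}. The closest earlier work is \cite{O3}, where the following scheme is carried out at $p=1/2$: differentiate in the intensity, study the transmission of four interfaces through an annulus with annulus SLE, and iterate a contraction at a fixed ratio of scales. There, a decay faster than $r^{-2}$ comes from invariance under rotations and color reversal. The second symmetry is lost when $p\ne1/2$. We replace it by a two-term expansion (Proposition~\ref{p.expansion}), which shows that the transfer of rotation-invariant perturbations across an annulus of ratio $K$ has rank one up to $o(K^{-2})$.

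\section{Quenched one-arm probabilities}\label{s.quenched}

For $R\in[2,\infty]$ and $(p,R)\ne(1/2,\infty)$, let
\[
W_{p,R}=\frac{\theta_R^\eta(p)}{\theta_R^{an}(p)},\qquad W'_{p,R}=\frac{\Pq_p[B_1\lr\partial B_R]}{\theta_R^{an}(p)},\qquad\kappa=\max(t,1/R).
\]

\begin{prop}\label{p.W}
These variables are bounded in $L^2$, and there exist $W,W'$ such that
\[
\|W_{p,R}-W\|_1+\|W'_{p,R}-W'\|_1\le C\kappa^c .
\]
\end{prop}

\begin{proof}
All bounds will be uniform, so we may assume $R<\infty$. Let $X=\theta^\eta_R(p)$. Let $E(r,R)=\{\overline\D_r\lr\partial B_R\}$, which we take to be the sure event if $r\ge R$.

\emph{Step 1: the cost of the first scales.} Let $X_r$ be the quenched probability that some modification of $\omega\cap\D_r$ realizes $0\lr\partial B_R$. It is a function of $\eta\setminus\D_r$, it increases with $r$, and it dominates $X$. We claim that, for some $C_0$,
\begin{equation}\label{e.cost}
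\E[X_r^k]\le Cr^{kC_0}\,\E[X^k]\qquad(k=1,2,\ r\ge1).
\end{equation}
Let $G_r$ be the event that $0\lr\partial\D_{3r}$ and that a black circuit in $\D_{3r}\setminus\D_{2r}$ surrounds $0$. By the Borel--Cantelli lemma, the quenched box-crossing estimates hold almost surely at all large dyadic scales. By the Harris inequality we can thus choose $C_0$ so that the event
\[
\mathcal H_r=\dense(r)\cap\dense(4r)\cap\{\Pq_{1/2}[G_r]\ge r^{-C_0}\}
\]
has probability tending to $1$. It depends only on $\eta\cap\D_{8r}$, and on it $X\ge r^{-C_0}X_r$, again by Harris. Therefore
\[
\E[X_r^k]\le r^{kC_0}\E[X^k]+\Pro[\mathcal H_r^c]\,\E[X_{8r}^k].
\]
For large $r$ we have $\Pro[\mathcal H_r^c]\le8^{-2C_0}/2$, and \eqref{e.cost} follows by iteration.

\emph{Step 2: the distant environment.} We claim that
\begin{equation}\label{e.var}
\E\big[\Var(X\mid\eta\cap\D_r)\big]\le Cr^{-c}\,\E[X^2].
\end{equation}
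Let $I_x$ be the quenched probability that the color of $x\in\eta$ is pivotal. Adding a black point helps the connection and adding a white point hinders it, so removing $x$ changes $X$ by at most $I_x$. By the Poincar\'e inequality \cite[Chapter 18]{LP} and the Mecke formula, the left side of \eqref{e.var} is at most
\[
\sum_{\rho=r,2r,4r,\dots}\E[\Sigma_\rho],\qquad \Sigma_\rho=\sum_{x\in\eta,\ \rho\le|x|<2\rho}I_x^2 .
\]
Let $G'_\rho$ be the event that black circuits surround $0$ in $\D_{\rho/4}\setminus\D_{\rho/8}$ and in $\D_{8\rho}\setminus\D_{4\rho}$, and that $\partial\D_{\rho/8}\lr\partial\D_{8\rho}$. Let $\mathcal G_\rho$ be the event that $\dense(50\rho)$ holds and:
\begin{itemize}
\item the cells meeting $\D_{20\rho}$ have diameter at most $\rho/1000$;
\item $\Pq_{1/2}[G'_\rho]\ge c$;
\item each cell centered in $\D_{3\rho}$ is joined to distance $\rho/20$ by a white path with $\Pq_{1/2}$-probability at most $\rho^{-c}$.
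\end{itemize}
This event depends only on $\eta\cap\D_{100\rho}$. For $c$ small enough, $\Pro[\mathcal G_\rho^c]\le C\rho^{-2C_0-1}$. By monotonicity, the last two conditions pass to every $p\ge1/2$.

Assume $\mathcal G_\rho$, and cover $\{\rho\le|x|<2\rho\}$ by a bounded number of discs $\D_{\rho/100}(z)$. For one of them, let $U$ be the set of cells contained in $\D_{\rho/10}(z)$, and condition on all colors outside $U$. Query successively each cell of $U$ adjacent to a cell outside $U$ or to a queried white cell. The remaining cells form islands, each surrounded by a black circuit that does not surround $0$. If an island meets $\partial B_R$, its circuit is not contained in the interior of $B_R$. So the colors of the islands are irrelevant, and the algorithm determines whether $0\lr\partial B_R$.

By \eqref{e.reveal}, the conditional pivotal probabilities of the points of $\D_{\rho/100}(z)$ have $\ell^2$ norm at most $C\rho^{-c}$. They vanish unless $0\lr\partial\D_{\rho/2}$ and $E(3\rho,R)$ both occur. Gluing with $G'_\rho$ shows that this has quenched probability at most $CX$. Minkowski's inequality now gives $\Sigma_\rho\le C\rho^{-c}X^2$ on $\mathcal G_\rho$.

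For every $\eta$, conditioning on the colors outside $\D_{100\rho}$ and using \eqref{e.reveal} with $\delta=1$ gives $\Sigma_\rho\le CX_{100\rho}^2$. This bound is independent of $\mathcal G_\rho$. With \eqref{e.cost} we get $\E[\Sigma_\rho]\le C\rho^{-c}\E[X^2]$, which proves \eqref{e.var}.

Note that $\E[X\mid\eta\cap\D_r]\le\E[X_r]\le Cr^{C_0}\E[X]$. Taking $r$ large and fixed in \eqref{e.var}, we obtain $\E[X^2]\le C\E[X]^2$. Thus $W_{p,R}$ is bounded in $L^2$, and so is $W'_{p,R}$ by \eqref{e.cost}.

\emph{Step 3: forgetting the target.} Let $r$ be large, let $\rho=r^M$ with $M\ge3$, and assume $\kappa\le\rho^{-3}$. Set
\[
q=\Pq_p[0\lr\partial B_R\mid E(2r,R)],\qquad q_0=\Pq_{1/2}[0\lr\partial B_\rho\mid E(2r,\rho)].
\]
We claim that $\E|q-q_0|\le C\rho^{-c}$, with $c$ independent of $M$. Given $\eta$, sample cell by cell three colorings $\omega^0,\omega^1,\omega^2$ with laws $\Pq_p$, $\Pq_p[\,\cdot\mid E(2r,R)]$ and $\Pq_p[\,\cdot\mid E(2r,\rho)]$. By Harris, we can maintain $\omega^0\le\omega^1,\omega^2$. First reveal the cells not contained in the interior of $B_\rho$ and their neighbors. Then keep revealing the neighbors of revealed cells that are white in $\omega^0$.

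If no revealed cell meets $\overline\D_{2r}$, the unrevealed component $U\supseteq\overline\D_{2r}$ is bordered by a circuit that is black in all three colorings. The conditional probability that $0$ is connected to the target is then $\Pq_p[0\lr\partial U\mid\overline\D_{2r}\lr\partial U]$, for both $\omega^1$ and $\omega^2$. Otherwise, up to a negligible event, $\omega^0$ has a white arm from scale $\sqrt\rho$ to scale $\rho/2$, which has annealed probability at most $C\rho^{-c}$. Finally, replacing $p$ by $1/2$ in $\Pq_p[0\lr\partial B_\rho\mid E(2r,\rho)]$ changes it by at most $Ct$ times the number of cells meeting $B_\rho$. This proves the claim.

\emph{Step 4: conclusion.} Let a bar denote conditional expectation given $\eta\setminus\D_r$. By \eqref{e.var} and independence, $\|\overline W_{p,R}-1\|_2\le Cr^{-c}$. Let $V=\Pq_p[E(2r,R)]/\E[X]$. Then $\E[V]\le\E[X_{4r}]/\E[X]\le Cr^{C_0}$. On $\dense(r)$, $V$ is a function of $\eta\setminus\D_r$, so $W_{p,R}=qV$ and $\overline W_{p,R}=\bar qV$.

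Fix $M$ large and $\delta>0$ small. By Markov's inequality, outside an event of probability $Cr^{-c}$,
\[
|\overline W_{p,R}-1|\le r^{-2\delta},\quad W_{p,R}\le r^{\delta},\quad V\le r^{C_0+1},\quad|q-q_0|+|\bar q-\bar q_0|\le r^{-2C_0-3}.
\]
Then $\bar q\ge r^{-C_0-1}/2$, and $W_{p,R}=\overline W_{p,R}\,q/\bar q$ is within $Cr^{-\delta}$ of $q_0/\bar q_0$. This last variable does not depend on $(p,R)$. With the $L^2$ bound, any two of the variables $W_{p,R}$ with $\kappa\le r^{-3M}$ are therefore within $Cr^{-c}$ in $L^1$. This proves the statement for $W_{p,R}$. For $W'_{p,R}$, write $W'_{p,R}=\overline W_{p,R}\,q'/\bar q$, where $q'$ is defined like $q$ with $B_1$ in place of $0$, and argue in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.quenched}]
Let $J_n$ be the interval of those $p$ for which $(n+1)^{-M}<\theta^{an}(p)\le n^{-M}$. On $J_n$ we have $t\le Cn^{-cM}$. So for $M$ large, $\|W_{p,\infty}-W\|_1\le Cn^{-3}$ on $J_n$. By monotone convergence, the same bound holds for the limits of $W_{p,\infty}$ at the two ends of $J_n$. By Borel--Cantelli, these limits are almost surely within $1/n$ of $W$ for large $n$. Since $\theta^\eta$ is monotone and $\theta^{an}$ varies by a factor $1+O(1/n)$ on $J_n$, we get $W_{p,\infty}=W+O(1/n)$ throughout $J_n$. Also $1/n\le Ct^c$ there. The proof for $W_{1/2,R}$ is identical.

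By Harris, $\theta^\eta(p)\ge c(\eta,z)\,\theta^{\eta-z}(p)$ for every $z\in\R^2$, with $c(\eta,z)>0$ independent of $p\ge1/2$. So the event $\{W>0\}$ is translation invariant up to null sets. Since $\E[W]=1$, ergodicity gives $W>0$ almost surely.
\end{proof}

\section{Proof of the sharp scaling relations}\label{s.main}

In this section we assume Propositions~\ref{p.key} and~\ref{p.mix}. We use the following elementary fact.

\begin{lem}\label{l.power}
Let $f$ be positive and continuous. Suppose that, for all large $R$, all $R'\in[R,2R]$ and all $s\in[1,2]$,
\[
\Big|\log\frac{f(sR')}{f(R')}-\log\frac{f(sR)}{f(R)}\Big|\le CR^{-c}.
\]
Then $f(R)=aR^{-\zeta}(1+O(R^{-c}))$ for some $a>0$ and $\zeta\in\R$.
\end{lem}

\begin{proof}
Summing over dyadic scales gives $\log(f(sR)/f(R))=k(s)+O(R^{-c})$, uniformly in $s$. The limit $k$ is continuous and $k(ss')=k(s)+k(s')$ when $ss'\le 2$, so $k(s)=-\zeta\log s$. A second summation shows that $\log(R^\zeta f(R))$ converges at rate $R^{-c}$.
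\end{proof}

\subsection{Crossing probabilities}

\begin{lem}\label{l.cross}
For $3\le R\le L(p)$,
\begin{equation}\label{e.flow}
|R\,\partial_R\Phi-\beta(p)\,\partial_p\Phi|\le CR^{-c}\qquad\text{and}\qquad|\partial_p^2\Phi|\le CR^{3/2}\log^3R.
\end{equation}
\end{lem}

\begin{proof}
Points at distance more than $\log R$ from the rectangle contribute negligibly, and we discard them. Let $d_0\le d_1$ be the distances from $x$ to the boundary of the rectangle and to its nearest corner. Suppose that $\D_r(x)$ is pivotal. Then, up to constant factors in the radii, there are four alternating arms from scale $r$ to scale $d_0$, three half-plane arms from $r\vee d_0$ to $d_1$, and one arm from $r\vee d_1$ to $R$, in disjoint regions (see \cite[Lemma 4.9]{V1}).

For the first bound, use \eqref{e.russo} and let $r(x)=\max(d_0/4,\log R)$. Up to a negligible error,
\[
\Pro_p[\Piv_{x,3r(x)}]\le C\Big(\frac{r(x)}{r(x)\vee d_1}\Big)^2\Big(\frac{r(x)\vee d_1}R\Big)^c .
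\]
The integral of this bound over $\{r\le r(x)\le2r\}$ is at most $Cr^2(r/R)^c$. Apply \eqref{e.key} where $d_0\ge4\log R$ and \eqref{e.trivial} elsewhere. The total is at most
\[
C\sum_{r\le R\text{ dyadic}}r^{-c}(r/R)^c+C\log^2R\,\Big(\frac{\log R}R\Big)^c\le CR^{-c'} .
\]

For the second bound, Russo's and Mecke's formulas write $\partial_p^2\Phi$ as the integral over $(x,y)$ of the expected mixed difference of $\un_{\cross(2R,R)}$ in the colors of two points added at $x$ and $y$. Let $r=\log R$. Up to a negligible event, each added point changes the coloring only within distance $r$. Suppose that the mixed difference is nonzero and $|x-y|\in[s,2s]$ with $s\ge100r$. Then each of $\D_r(x)$ and $\D_r(y)$ is pivotal for some color of the other point, and $\D_{3s}(x)$ is pivotal. We retain the arms around $x$ and around $y$ within distance $s/10$, and those outside $\D_{3s}(x)$.

We bound the half-plane three-arm probability by the four-arm probability and ignore the arm at the corner. The event around $x$ then has probability at most $C(r/\min(s,d_1))^{5/4}$. Its integral over a square of side $O(s)$ is at most $Cr^{5/4}s^{3/4}$, and the same holds for $y$. The outer event has probability at most $C(s/(s\vee d_1))^{5/4}$. Its sum over a grid of squares of side $s$ is at most $C(R/s)^{3/4}$. Scale $s$ thus contributes at most $Cr^{5/2}s^{3/4}R^{3/4}$. The pairs with $|x-y|\le100r$ contribute at most $Cr^4R^{3/4}$. Summing over dyadic $s\le CR$ ends the proof.
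\end{proof}

At $p=1/2$, the first bound gives a polynomial rate in Cardy's formula for the rectangle. The proof applies to any aspect ratio.

\subsection{The correlation length}

\begin{proof}[Proof of \eqref{e.L}]
Let $t$ be small and $L=L(p)$. Integrate the first estimate of \eqref{e.flow} against $dR/R$ from $\sqrt L$ to $L$:
\[
1-\eps_0-\Phi(p,\sqrt L)=\beta(p)\int_{\sqrt L}^L\partial_p\Phi\,\frac{dR}R+O(L^{-c}).
\]
By \eqref{e.orders}, the left side belongs to $[\eps_0/2,1]$ and the integral is of order $L^{3/4}$. Hence $\beta(p)\asymp t$, and at $R=L$ we have
\[
R\,\partial_R\Phi=\beta(p)\,\partial_p\Phi\,(1+O(L^{-c}))>0 .
\]
Moreover $\Phi(p,R)<1-\eps_0$ for $1\le R<L$. By the implicit function theorem, $L$ is $C^1$ and decreasing for small $t$, and $-L/L'=\beta(p)+O(L^{-3/4-c})$. By \eqref{e.keynu}, changing $\beta(p)$ by this amount preserves \eqref{e.key}, hence also \eqref{e.flow}. So from now on we take
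\[
\beta=-L/L'\quad\text{for small }t>0 .
\]
Let $p(\ell)=1/2+t(\ell)$ be the inverse function of $L$. Then $\ell\,p'(\ell)=-\beta(p(\ell))$.

Let $3\le R\le\ell$ and $s\in[1,2]$. Integrating \eqref{e.flow} along the flow, and using $\beta(1/2)=0$, we get
\[
\Phi(p(s\ell),sR)=\Phi(p(\ell),R)+O(R^{-c}),\qquad\Phi(1/2,sR)=\Phi(1/2,R)+O(R^{-c}).
\]
Subtract these equalities and expand in $p$ at $1/2$, using the second estimate of \eqref{e.flow}. With $\Phi'(R)=\partial_p\Phi(1/2,R)$, this gives
\[
t(s\ell)\,\Phi'(sR)=t(\ell)\,\Phi'(R)+O\big(R^{-c}+(R/\ell)^{3/2}\log^3R\big).
\]
Both main terms are of order $(R/\ell)^{3/4}$. Fix a small $\delta>0$. For large $\ell_0$, take $R=\ell_0^{1-\delta}$. Then, for all $\ell\in[\ell_0,2\ell_0]$,
\[
\log\frac{t(s\ell)}{t(\ell)}=\log\frac{\Phi'(R)}{\Phi'(sR)}+O(\ell_0^{-c'}).
\]
The main term on the right does not depend on $\ell$. Lemma~\ref{l.power} therefore applies to $t(\ell)$, and the exponent is $3/4$ by \eqref{e.orders}. Inverting gives \eqref{e.L}.
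\end{proof}

\subsection{Critical arm probabilities}

\begin{lem}\label{l.tail}
Let $p=1/2$, and let $A$ be $\{0\lr\partial B_R\}$ or $\arm_4(a,R)$ with $a\in[1,2]$. For large $R$ and $\log R\le\rho\le R/10$,
\[
\int_{|x|\ge\rho}|\mu_x(A)|\,dx\le C\rho^{-c}\,\Pro_{1/2}[A].
\]
\end{lem}

\begin{proof}
Let $j\in\{1,4\}$ be the number of arms. Since $\Pro_{1/2}[A]\asymp\alpha_j(R)$, negligible terms may be ignored.

For $x\in B_{R/2}$, take $r=|x|/100$. On $\Piv_{x,3r}(A)$ there are $j$ arms from scale $2$ to $|x|/4$ and from $2|x|$ to $R$. By quasi-multiplicativity, this has probability at most $C\Pro_{1/2}[A]$. So \eqref{e.key} gives the required bound for these points.

For the other $x$ within distance $\log R$ of $B_R$, let $d$ be the distance to $\partial B_R$, and take $r=\max(d/100,\log R)$. On $\Piv_{x,3r}(A)$ there are $j$ arms up to scale $R/4$. There are also three alternating arms inside $B_R$, hence in a half-plane, from scale $200r$ to scale $R/10$ around the boundary point nearest to $x$. For $j=1$, this is because the cluster of $0$ reaches the disc without touching $\partial B_R$, so it has a white arm on each side. For $j=4$, the number of interfaces from $\partial B_a$ to $\partial B_R$ is even, so it can change only if at least two interfaces from $\partial B_a$ reach the disc before $\partial B_R$. Hence $\Pro_{1/2}[\Piv_{x,3r}(A)]\le C(r/R)^2\Pro_{1/2}[A]$. By \eqref{e.key}, and by \eqref{e.trivial} where $d\le100\log R$, these points contribute at most $C(R^{-c}+R^{-1}\log^3R)\Pro_{1/2}[A]$.
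\end{proof}

Define
\[
J(p,R)=(R\,\partial_R-\beta(p)\,\partial_p)\log\theta_R^{an}(p).
\]
By Proposition~\ref{p.W}, H\"older's inequality and interpolation between $L^1$ and $L^2$,
\begin{equation}\label{e.local}
\big|\E[n_\rho W_{p,R}]-\E[n_\rho W]\big|\le\|n_\rho\|_4\,\|W_{p,R}-W\|_{4/3}\le C\rho\,\kappa^c .
\end{equation}

\begin{proof}[Proof of \eqref{e.one}]
Fix a small $\delta>0$ and let $\rho=R^\delta$. By \eqref{e.russo}, Lemma~\ref{l.tail} and \eqref{e.local},
\[
J(1/2,R')=2\,\E[n_\rho W]+O(R^{-c})\qquad\text{for all }R'\in[R,2R].
\]
Summing over dyadic scales, we find $\zeta$ such that
\begin{equation}\label{e.zeta}
J(1/2,R)=-\zeta+O(R^{-c}),\qquad2\,\E[n_{R^\delta}W]=-\zeta+O(R^{-c}).
\end{equation}
Integration gives $\theta^{an}_R(1/2)=a_0R^{-\zeta}(1+O(R^{-c}))$ with $a_0>0$. By Proposition~\ref{p.W}, we have $\alpha_1(R)/\theta_R^{an}(1/2)=\E[W']+O(R^{-c})$, and $\E[W']\ge1$.

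It remains to identify $\zeta$. By quasi-multiplicativity, $\alpha_1(r,Kr)\asymp K^{-\zeta}$. By Lemmas~\ref{l.regular} and~\ref{l.arcs} below, $\alpha_1(r,Kr)$ has the same limit as on the triangular lattice when $r\to\infty$. This limit is $K^{-5/48+o(1)}$ \cite{LSW02}, so $\zeta=5/48$.
\end{proof}

\begin{proof}[Proof of \eqref{e.four}]
Let $\rho=R^\delta$, $s\in[1,2]$ and $R'\in[R,2R]$. By \eqref{e.russo} and Lemma~\ref{l.tail},
\[
\log\frac{\alpha_4(sR')}{\alpha_4(R')}=\log\frac{\alpha_4(1,sR')}{\alpha_4(s,sR')}+2\int_1^s\E_{1/2}[n_\rho\mid\arm_4(a,aR')]\,\frac{da}a+O(\rho^{-c}).
\]
Apply Proposition~\ref{p.mix} to $f=1$ and to $f=n_\rho/\|n_\rho\|_2$. Since $\alpha_4(a,R)\asymp R^{-5/4}$, we have $k(1,a)\asymp1$. For small $\delta$, the right side is thus within $O(R^{-c})$ of a number that does not depend on $R'$. Lemma~\ref{l.power} and \eqref{e.orders} conclude.
\end{proof}

\subsection{The percolation function}

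\begin{proof}[Proof of \eqref{e.theta}]
Let $p=p(\ell)$ with $\ell$ large, $R\ge\ell^2$, $\rho=\ell^\delta$ and $A=\{0\lr\partial B_R\}$. By \eqref{e.russo},
\[
J(p,R)=\frac1{\Pro_p[A]}\int\big(2\mu_x(A)-\beta(p)\nu_x(A)\big)\,dx ,
\]
and $\Pro_p[A]\ge\theta^{an}(p)\ge c\alpha_1(\ell)$ by Theorem~\ref{t.V}. We split the integral into three parts.

In $\D_\rho$, the first term contributes $2\E[n_\rho W_{p,R}]=-\zeta+O(\ell^{-c})$, by \eqref{e.local} and \eqref{e.zeta}. For the second, Mecke's formula gives $\int_{\D_\rho}\nu_x(A)\,dx\le p^{-1}\E_p[|\eta\cap\D_\rho|\un_A]$. So it contributes at most $Ct\rho^2\|W_{p,R}\|_2=O(\ell^{-c})$.

For $\rho\le|x|\le\ell\log^2\ell$, apply \eqref{e.key} with $r=\min(|x|,\ell)/100$. The pivotal event implies $\arm_1(1,25r)$ and $\arm_1(2|x|,\ell)$, so it has probability at most $C\alpha_1(\ell)$. This part contributes $O(\rho^{-c}+\ell^{-c}\log^4\ell)$.

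For $|x|\ge\ell\log^2\ell$, apply \eqref{e.trivial} with $r=|x|/100$. On the pivotal event, a white path leaves $\D_{3r}(x)$ and goes around the origin. By \eqref{e.peierls}, this has probability at most $Ce^{-c|x|/\ell}$. This part is negligible at scale $\ell$.

Hence $J(p(\ell),R)=-5/48+O(\ell^{-c})$, uniformly in $R\ge\ell^2$. Now
\[
s\,\frac d{ds}\log\theta^{an}_{sR}(p(s\ell))=J(p(s\ell),sR).
\]
Integrating in $s$ and letting $R\to\infty$, we obtain for $s\in[1,2]$
\[
\frac{\theta^{an}(p(s\ell))}{\theta^{an}(p(\ell))}=s^{-5/48}(1+O(\ell^{-c})).
\]
So $\ell^{5/48}\theta^{an}(p(\ell))$ converges to a positive limit at a polynomial rate. Since $\frac43\cdot\frac5{48}=\frac5{36}$, \eqref{e.theta} follows from \eqref{e.L}.
\end{proof}

\subsection{The quenched correlation length}

\begin{proof}[Proof of Corollary~\ref{c.quenched}]
Only the estimate on $L^\eta$ remains to be proved. Let $\tilde t(R)$ be the analogue of $t(R)$ for $\eps_0/2$. The upper bound on $\partial_p\Phi$ gives $\tilde t(R)\ge(1+c)t(R)$. So the estimates of Subsection~\ref{ss.known} hold at scale $R$ for all $t\le(1+c)t(R)$.

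Let $R_n=n^M$ and $p_n^\pm=1/2+t(R_n)(1\pm n^{-\delta})$. By \eqref{e.orders},
\[
\pm\big(\Phi(p_n^\pm,R_n)-(1-\eps_0)\big)\ge cn^{-\delta}.
\]
For $R\in[R_n,R_{n+1}]$,
\[
\cross(2R_{n+1},R_n)\subseteq\cross(2R,R)\subseteq\cross(2R_n,R_{n+1}).
\]
Let $h=R_{n+1}/R_n-1$, and pass from one extreme event to the other by moving one side at a time. If they differ, either there are three half-plane arms from scale $ChR_n$ to scale $h^{1/4}R_n$ around one of $O(1/h)$ points, or there is an arm from scale $Ch^{1/4}R_n$ to scale $R_n/2$ around a corner. So their $\Pro_{p_n^\pm}$-probabilities differ by $O(n^{-c})$, with $c$ independent of $M$. Take $\delta<\min(c,1)$.

For large $M$, the variance bound and Borel--Cantelli show that, almost surely for large $n$, the quenched probabilities of the two extreme events at $p_n^\pm$ are within $1/n$ of the annealed ones. By monotonicity in $p$, for all large $R$, $\Pq_p[\cross(2R,R)]$ is therefore less than $1-\eps_0$ if $t\le t(R)(1-R^{-c})$, and greater than $1-\eps_0$ if $t\ge t(R)(1+R^{-c})$. We conclude by \eqref{e.L}.
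\end{proof}

\section{Four interfaces across an annulus}\label{s.annulus}

\subsection{The scaling limit in irregular annuli}

By \emph{continuum percolation} we mean the scaling limit of the quad-crossing events of critical percolation on the triangular lattice. Its law in a simply connected domain is invariant under conformal maps and reflections \cite{CN06}, \cite[Section 2.3]{GPS13}. Crossing events are continuous in probability under uniform perturbations of the quad, and they are determined by the crossings of the quads that avoid a given smooth cut \cite[Lemma 5.1 and Theorem 1.19]{SS}.

\begin{defi}
Consider a sequence of deterministic tilings by convex polygons with vertices of degree three, whose cells are colored independently with parameters $p_n\to1/2$. It is \emph{regular} if:
\begin{enumerate}
\item[(R1)] the diameters of the cells tend to $0$, locally uniformly;
\item[(R2)] the joint laws of the crossing events of rational polygonal quads converge to those of continuum percolation;
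\item[(R3)] for every compact set and $d>0$, the probability that some point of the set has six disjoint arms $BBWBBW$ from distance $s$ to distance $d$ tends to $0$, as $n\to\infty$ and then $s\to0$.
\end{enumerate}
\end{defi}

Hexagonal tilings of vanishing mesh, with $p_n=1/2$, form a regular sequence. By continuity of crossing events, (R2) extends to uniformly convergent sequences of quads. It also implies that the probability of a monochromatic arm from distance $s$ to distance $d$ around a given point tends to $0$ as $n\to\infty$ and then $s\to0$, locally uniformly in the point.

\begin{lem}\label{l.regular}
Let $r_n\to\infty$ and $r_n/L(p_n)\to0$. Along a subsequence, the Voronoi tilings scaled by $1/r_n$ can be coupled so as to form almost surely a regular sequence.
\end{lem}

\begin{proof}
(R1) and (R2) hold in probability, the latter by (U). Consider the quenched probabilities of the events in (R3), for rational $s,d$ and the sets $B_k$, $k\in\mathbb N$. Along a subsequence they converge jointly in law. By Skorokhod's theorem we may make all these convergences almost sure. The limits are monotone in $s$, and by \eqref{e.six} and a union bound their expectations are $O(s^{c_1})$. So they tend to $0$ almost surely as $s\to0$.
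\end{proof}

Consider annuli $D\setminus H$, where $D$ is an open and $H$ a closed Jordan domain with piecewise smooth boundary. A family of annuli is \emph{bounded} if there is $M$ such that each of them satisfies
\[
\D_{1/M}\subseteq H\subseteq\D_\rho\subseteq\D_{2\rho}\subseteq D\subseteq\D_M\quad\text{for some }\rho .
\]
No uniform regularity of the boundaries is assumed. Each annulus is conformally equivalent to a cylinder $(0,T)\times\R/2\pi\Z$, and $T$ is its modulus. Results close to the next lemma, for more restricted boundaries, appear in \cite[Section 3]{O3}.

\begin{lem}\label{l.arcs}
Take a regular sequence and a bounded sequence of annuli whose moduli tend to $T$. Let $I_n,J_n$ be boundary arcs that converge, in the coordinates of the cylinder, to disjoint closed nondegenerate arcs $I,J$. Then the probability that a black path joins $I_n$ to $J_n$ in the annulus converges, and its limit depends only on $(T,I,J)$. The same holds for the joint law of finitely many such events, and the limit is invariant under the isometries of the cylinder.
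\end{lem}

\begin{proof}
After a linear rescaling tending to the identity, the uniformizing maps $f_n$ are defined on the same cylinder $S=[0,T]\times\R/2\pi\Z$. Along a subsequence they converge in its interior to a conformal map $f$. We pull the colorings back to $S$. The \emph{depth} of a point is its distance to $\partial S$. Fix $\eps>0$. In what follows, $n\to\infty$ after all the other parameters have been fixed.

\emph{Step 1: arms at a given boundary point.} For each $d>0$, the probability of a monochromatic path from distance $\delta$ to distance $d$ around $z\in\partial S$ tends to $0$ with $\delta$, uniformly in $z$. Indeed, by the length--area inequality, some half-circle around $z$ of radius in $(\delta,\sqrt\delta)$ has an image of length at most $C|\log\delta|^{-1/2}$. On the other hand, a connected set of diameter at least $d/2$ has an image of diameter at least $c(d)$. To see this, note that Brownian motion from either of two fixed interior points hits the set before leaving $S$ with probability at least $c'(d)$, while in $\D_M$ it is unlikely to hit a very small set away from its starting point. So the path yields a Euclidean arm across a deterministic annulus of large ratio.

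\emph{Step 2: paths that approach the boundary are attached to it.} Let $d_0$ be small compared with $T$ and with the distances between the endpoints of $I$ and $J$. By Step 1, we can choose $d\ll d_0$ with $2\pi/d\in\mathbb N$ such that, with probability at least $1-\eps$:
\begin{itemize}
\item[(a)] no monochromatic path of diameter at least $d_0$ comes within $10d$ of these endpoints.
\end{itemize}
We claim that, for all small $\delta$, with probability at least $1-3\eps$:
\begin{itemize}
\item[(b)] every monochromatic path of diameter at least $3d$ through a point $z$ of depth at most $\delta$ is joined to $\partial S$, within distance $3d$ of $z$, by a path of its color.
\end{itemize}
We use Kesten's fence argument \cite{Kes87}. Cut $\partial S$ into intervals of length $d$. Choose $\delta'\ll d$ such that, with probability at least $1-\eps$, no monochromatic path of diameter at least $d$ comes within $2\delta'$ of a cut point. A path as in (b) must then cross, from depth $\delta$ to depth $\delta'$, the rectangle $U$ that lies between these depths over one of the intervals.

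In each such rectangle and for each color, explore the leftmost crossing $\gamma_1$, then the leftmost crossing $\gamma_2$ disjoint from $\gamma_1$ on its right, and so on. Every crossing of that color shares a cell with some $\gamma_i$. The number of the $\gamma_i$ is tight, uniformly in $\delta\le\delta'/2$. Indeed, cover the circle at depth $3\delta'/4$ by finitely many discs, so small that an arm from each to distance $\delta'/8$ has probability at most $1/2$, and apply the BK inequality.

Condition on the exploration of $\gamma_1,\dots,\gamma_i$. Let $z_i\in\partial S$ be the projection of the endpoint of $\gamma_i$ at depth $\delta$. Consider the part of the half-annulus of center $z_i$ and radii $2\delta,\delta'/2$ that lies to the right of $\gamma_i$. Explored cells are small, so the only ones that meet this region are those of $\gamma_i$. If $\gamma_i$ is not joined to $\partial S$ in this region, unexplored cells of the opposite color cross the half-annulus. By Step 1, the conditional probability of this tends to $0$ with $\delta$. With tightness, this proves the claim.

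\emph{Step 3: moving away from the boundary.} Assume (a) and (b). Then any black path from the $\delta$-neighborhood of $I$ to that of $J$ extends to a black path from $I_n$ to $J_n$.

Conversely, let $S'$ be the set of points of depth at least $\delta/4$, and let $I',J'\subset\partial S'$ be the arcs over $I,J$. If a black path joins $I_n$ to $J_n$, then one joins $I'$ to $J'$ in $S'$. Otherwise, lift the path and the arcs to the universal cover, and restrict to a long rectangle that contains them. By duality, a white path in the corresponding part of the lift of $S'$ separates the lifts of $I'$ and $J'$. It has diameter at least $d_0$. By (a) and (b), those of its ends that lie over $\partial S$ can be joined in white to $\partial S$, on the same side of the lifted arcs. The resulting white set blocks the lifted black path, a contradiction.

\emph{Step 4: reduction to finitely many quads.} Let $\gamma$ be a self-avoiding chain of black cells from $I'$ to $J'$ in $S'$. Let $k(\gamma)$ be the largest number of cells that can be chosen in order along $\gamma$ with consecutive ones at distance at least $1/10$. By the BK argument of Step 2, there is $k_0$ such that, with probability at least $1-\eps$, every such chain has $k(\gamma)\le k_0$. Let $s'=\delta/(100k_0)$. By (R3), there is $s\ll s'$ such that, with probability at least $1-\eps$, no point of depth at least $\delta/10$ has six arms $BBWBBW$ from distance $2s$ to distance $s'$.

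Suppose that two cells of $\gamma$ are within distance $s$, that the part of $\gamma$ between them has diameter at least $1$, and that the parts before and after them have diameter at least $\delta/8$. The two cells are then joined by a black path within distance $s'$, since otherwise a white path would separate them and create six arms. Use this path as a shortcut, and erase loops. This decreases $k(\gamma)$: a chosen sequence has at most one cell in the shortcut, and can be given at least two cells in the removed part. So the procedure stops after at most $k_0$ steps, with a chain of depth at least $\delta/8$.

Let $\hat I,\hat J$ be the closed $\delta/2$-neighborhoods of $I,J$ for the sup norm. Keep the part of the final chain from its last visit to $\hat I$ to its next visit to $\hat J$. Any two of its points within distance $s$ are joined by a subpath of diameter less than $1$. Hence its $s/3$-neighborhood contains no loop around the cylinder. It therefore crosses a quad in the interior of $S$, drawn on a fixed fine grid, with distinguished sides on $\partial\hat I$ and $\partial\hat J$.

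We have found a finite family of quads such that, up to probability $C\eps$, $I_n\lr J_n$ occurs if and only if one of them is crossed. By Step 3, this remains true if we add any quads whose distinguished sides lie within $\delta$ of $I$ and $J$. So, given two sequences as in the lemma, we can use the same $\delta$ and the same family for both. By (R2), the joint law of the crossings of the quads $f_n(Q)$ converges to that of the quads $f(Q)$ in continuum percolation.

\emph{Step 5: this law does not depend on $f$.} Here we also allow $f$ to be anticonformal. Cut $S$ along a segment that joins its boundary circles. For the quads that avoid the segment, the claim is invariance in a simply connected domain. Any other quad lies in a simply connected subdomain $V$, and its crossing event is almost surely a function of the crossings of the quads of $V$ that avoid the segment. By invariance in $V$, this function does not depend on $f$. This proves the claim and the lemma.
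\end{proof}

A \emph{marked annulus} $(H,D)$ is an annulus with four marks on each boundary, the arcs between them being alternately black and white. Let $\Four(H,D)$ be the event that the four interfaces from the inner marks end at the outer marks. By duality, this says that black paths in the annulus match the two inner black arcs with the two outer black arcs, and join no other pair of black arcs. Equivalently, four alternating arms join the four inner arcs to the four outer arcs, each arm having the color of the arcs that it joins.

Let $\mathcal X$ be the compact set $\{x_1\le x_2\le x_3\le x_4\le x_1+2\pi\}$ modulo $2\pi(1,1,1,1)$. Mapping the annulus onto $\{e^{-T}<|z|<1\}$, we encode the outer and inner marks by their arguments $x,y\in\mathcal X$, the arcs $(x_1,x_2)$ and $(y_1,y_2)$ being black. The map $\tau x=(x_2,x_3,x_4,x_1+2\pi)$ exchanges the colors. We write $x+\phi$ for $x+\phi(1,1,1,1)$.

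\begin{cor}\label{c.Z}
There is a continuous function $Z(T,x,y)$ on $[1,\infty)\times\mathcal X^2$, also written $Z(H,D)$, such that along any regular sequence
\[
\mathbf P[\Four(H,D)]-Z(H,D)\longrightarrow0
\]
uniformly over any bounded family of marked annuli of modulus at least $1$. It is symmetric in $(x,y)$, invariant under $\tau^2$ in each variable and under joint rotations, and zero when two marks on the same boundary coincide. Moreover $Z\le Ce^{-5T/4}$.
\end{cor}

\begin{proof}
Take a bounded sequence of marked annuli whose parameters converge. If the limiting marks are distinct, Lemma~\ref{l.arcs} shows that the probabilities converge to a limit depending only on the limiting parameters. Otherwise they tend to $0$ by Step 1 above. Uniformity follows by compactness, and continuity by a diagonal argument. The last bound follows from \eqref{e.orders} and Lemma~\ref{l.regular}.
\end{proof}

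\subsection{Fourier coefficients}

For $n_1>n_2>n_3>n_4$, all in $\Z$ or all in $\Z+\frac12$, let $\varphi_n(x)=\det(e^{in_jx_k})_{j,k}$. These functions are total among the $\tau^2$-invariant functions of $L^2(\mathcal X)$. Indeed, the $\tau$-odd part of such a function extends to an antisymmetric function on $\R^4$ that is $2\pi$-periodic in each variable, and the $\tau$-even part to an antiperiodic one. Let
\[
\Psi(x)=\prod_{j<k}\Big(\sin\frac{x_k-x_j}2\Big)^{1/3}.
\]

\begin{lem}\label{l.fourier}
Let $\psi$ be smooth and compactly supported in the interior of $\mathcal X$. There are numbers $k(\psi)$ and $\gamma_n(\psi)$, with $\gamma_n(\psi)=0$ unless $\sum_jn_j=\pm2$, such that for each $n$
\[
\iint Z(T,x,y)\varphi_n(x)\psi(y)\,dx\,dy=k(\psi)\,e^{-5T/4}\int\Psi\varphi_n+\gamma_n(\psi)\,e^{-2T}+O_{n,\psi}(e^{-9T/4}).
\]
\end{lem}

\begin{proof}
On the hexagonal tiling of $\{e^{-T}<|z|<1\}$, explore the interface from the outer mark $x_j$, stopped before it leaves a small neighborhood of this mark. It converges to SLE$_6$ \cite{Smi,CN07}. By locality \cite{LSW01} and \cite[Theorem 1.1]{Zhan}, the limit is, up to a time change, a stopped annulus SLE$_6$. This means that the modulus decreases at unit speed, $x_j$ moves like $\sqrt6$ times a standard Brownian motion, and the other marks move with velocities $h_T(x_k-x_j)$ and $g_T(y_k-x_j)$, where
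\[
h_T(\phi)=\cot\frac\phi2+4\sum_{m\ge1}\frac{\sin m\phi}{e^{2mT}-1},\qquad g_T(\phi)=2\sum_{m\ge1}\frac{\sin m\phi}{\sinh mT}.
\]
Given the discrete exploration, the conditional probability of $\Four$ is its probability in the slit annulus. By Corollary~\ref{c.Z}, the expectation of $Z$ is therefore constant along the stopped diffusion. This diffusion has smooth coefficients while the marks are distinct, and $Z$ is continuous. So in that region, in the sense of distributions,
\[
\partial_TZ=3\,\partial_{x_j}^2Z+\sum_{k\ne j}h_T(x_k-x_j)\,\partial_{x_k}Z+\sum_kg_T(y_k-x_j)\,\partial_{y_k}Z .
\]
Averaging over $j$ gives $\partial_TZ=\mathcal LZ+\mathcal E_TZ$. Here $\mathcal E_T$ is a first-order operator whose coefficients are $O(e^{-T})$ in $C^1$, and
\[
\mathcal L=\frac34\Delta_x+\frac14\sum_{j<k}\cot\frac{x_j-x_k}2\,(\partial_{x_j}-\partial_{x_k}).
\]
This is a Calogero--Sutherland operator. Its link with SLE is due to Cardy \cite{Car}, and the triangular structure below to Sutherland \cite{Sut}.

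We may test the equation against $\varphi_n(x)\psi(y)$ without boundary terms. Indeed, insert a cutoff at distance $\delta$ from $\partial\mathcal X$. Since $\varphi_n$ is divisible by each $\sin\frac{x_j-x_k}2$, the additional terms are $O(1/\delta)$ on a set of volume $O(\delta)$, where $Z$ tends to $0$ uniformly.

Let $z=e^{ix_j}$ and $w=e^{ix_k}$, and let $m=a-b$ be a positive integer. Since $\cot\frac{x_j-x_k}2=i\frac{z+w}{z-w}$,
\begin{multline*}
-(\partial_{x_j}-\partial_{x_k})\Big[\cot\frac{x_j-x_k}2\,(z^aw^b-z^bw^a)\Big]\\
=m(z^aw^b-z^bw^a)+2\sum_{l=1}^{m-1}(m-2l)z^{a-l}w^{b+l}.
\end{multline*}
It follows that
\[
\mathcal L^*\varphi_n=-\lambda_n\varphi_n+\sum_{n'}c_{nn'}\varphi_{n'},\qquad\lambda_n=\frac34|n|^2-\frac14(3n_1+n_2-n_3-3n_4),
\]
where the sum is over $n'$ with $n'-n\in\Z^4$, $\sum n'_j=\sum n_j$ and $|n'|<|n|$. For $n^0=(\frac32,\frac12,-\frac12,-\frac32)$ we get $\lambda_n=5/4$. For $(2,1,0,-1)$ and $(1,0,-1,-2)$ we get $\lambda_n=2$. In these three cases the sum is empty. Every other $n$ has $|n|\ge3$, so $\lambda_n\ge\frac34|n|^2-\frac{\sqrt{20}}4|n|>3$.

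Since $Z\le Ce^{-5T/4}$, the integrals $z_n(T)$ of the statement satisfy
\begin{equation}\label{e.ode}
z_n'=-\lambda_nz_n+\sum_{n'}c_{nn'}z_{n'}+O(e^{-9T/4}).
\end{equation}
The operator $\mathcal L$ is symmetric for the weight $\Psi^2$, and $\Psi^3$ is a nonzero multiple of $\varphi_{n^0}$. Hence $\mathcal L\Psi=-\frac54\Psi$. As $\Psi$ vanishes on $\partial\mathcal X$, the functions $e^{-5T/4}\int\Psi\varphi_n$ solve \eqref{e.ode} without error term. The equation for $n^0$ allows us to choose $k(\psi)$ such that $z_n-k(\psi)e^{-5T/4}\int\Psi\varphi_n$ is $O(e^{-9T/4})$ for $n=n^0$. These differences also solve \eqref{e.ode}, and the lemma follows by induction on $|n|^2$.
\end{proof}

\subsection{A two-term expansion}\label{ss.expansion}

Let $g$ map $D$ conformally onto $\D_1$, with $g(z)\sim z/\rad(D)$ at $0$. Let $\tilde g$ map the complement of $H$ onto that of $\overline\D_1$, with $\tilde g(z)\sim z/\capa(H)$ at $\infty$. Here $\rad(D)$ and $\capa(H)$ are positive. Let $x(D),y(H)\in\mathcal X$ encode the images of the marks under these maps.

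\begin{lem}\label{l.moduli}
Suppose that $0\in H\subseteq\D_{\rho_1}$ and $\D_{\rho_2}\subseteq D$, with $\varrho=\rho_1/\rho_2$ small. The parameters of $(H,D)$ can be chosen so that
\begin{gather*}
T=\log\frac{\rad(D)}{\capa(H)}+O(\varrho),\qquad x=x(D)+O(\varrho),\qquad y=y(H)+O(\varrho),\\
\Psi(x)\Psi(y)=\Psi(x(D))\Psi(y(H))(1+O(\varrho)).
\end{gather*}
\end{lem}

\begin{proof}
Let $f$ map $D\setminus H$ onto $\{e^{-T}<|z|<1\}$, and consider the single-valued function
\[
w(z)=\log\frac{z\,f(z)}{\capa(H)\,g(z)\,\tilde g(z)} .
\]
By Koebe's estimates, $\capa(H)\tilde g(z)/z=1+O(\varrho)$ on $\{|g|\ge1/2\}$, and $\rad(D)g(z)/z=1+O(\varrho)$ on $\{|\tilde g|\le2\}$. So $\mathrm{Re}\,w$ is $O(\varrho)$ on $\partial D$, and is $\log(\rad(D)/\capa(H))-T+O(\varrho)$ on $\partial H$. The function $w\circ f^{-1}$ has the same mean on both boundary circles. This gives the estimate on $T$, and then $\mathrm{Re}\,w=O(\varrho)$ everywhere. Rotate $f$ so that this mean is real.

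In the coordinate $g$, the function $\log(f/g)$ has real part $O(\varrho)$ on $\{1/2\le|g|\le1\}$, and $0$ on the unit circle. By reflection, its derivative is $O(\varrho)$ on the circle. It equals $w+O(\varrho)$ there, so it is itself $O(\varrho)$. Thus $f\circ g^{-1}$ is within $O(\varrho)$ of the identity in $C^1$ on the circle, and it multiplies the lengths of chords by $1+O(\varrho)$. The same argument applies to $e^Tf\circ\tilde g^{-1}$.
\end{proof}

\paragraph{Peeling.} The following exploration will also be used in Section~\ref{s.transfer}. Consider a colored tiling with small cells. Let $H_0$ be the union of the cells meeting $\D_3$, with its holes filled. A \emph{switch} is a point of its boundary where the color changes. To obtain $H_i$ from $H_{i-1}$, repeat the following step as long as possible: add all the exterior cells that touch a switch and are contained in $\D_{3e^i}$, fill the holes, and reveal the colors of everything added. Let $\iota$ be the first $i\ge1$ such that $H_i$ has at most four switches, and let $H=H_\iota$. We use its switches as marks when there are four.

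The colors outside $H$ have not been examined, and the construction commutes with rotations. Every boundary cell of $H_i$ is joined to $H_0$ by a path of its color, and every switch of $H_i$ is close to $\partial\D_{3e^i}$. So $\iota>i$ implies six alternating arms from radius $4$ to radius $2e^i$. By \eqref{e.six},
\begin{equation}\label{e.iota}
\Pro[\iota>i]\le Ce^{-(2+c_1)i}+o(1)
\end{equation}
as the mesh tends to $0$.

\begin{prop}\label{p.expansion}
There are $c_0\ge0$ and a continuous function $\Xi$ on $\mathcal X^2$, with $\int_0^{2\pi}\Xi(x,y+\phi)\,d\phi=0$, such that, uniformly in $(x,y)$,
\begin{equation}\label{e.exp1}
Z(T,x,y)=c_0e^{-5T/4}\Psi(x)\Psi(y)+e^{-2T}\,\Xi(x,y)+o(e^{-2T}).
\end{equation}
Consequently, let $u(H)=c_0\capa(H)^{5/4}\Psi(y(H))$ and $v(D)=\rad(D)^{-5/4}\Psi(x(D))$. In the setting of Lemma~\ref{l.moduli}, uniformly as $\varrho\to0$,
\begin{equation}\label{e.exp2}
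Z(H,D)=u(H)v(D)+\Big(\frac{\capa(H)}{\rad(D)}\Big)^2\,\Xi(x(D),y(H))+o(\varrho^2).
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{l.moduli}, \eqref{e.exp2} follows from \eqref{e.exp1}. To prove \eqref{e.exp1}, we work on the hexagonal tiling, and write $o_*(1)$ for a term that tends to $0$ with the mesh when all other parameters are fixed. Let $D$ be the disc $\D_{e^T}$ with marks $x$, and mark the unit circle by $y$. Let $\chi_y$ be the indicator that $H$ has four switches and that interfaces join them to the four marks of the unit circle.

On $\{\iota\le T-10\}$, the event $\Four(\overline\D_1,D)$ occurs exactly when $\chi_y=1$ and $\Four(H,D)$ occurs. By Corollary~\ref{c.Z} and \eqref{e.iota}, the function $Y=Z$ thus satisfies
\begin{equation}\label{e.mean}
Y(T,x,y)=\E[\chi_y\,Y(H,D);\,\iota\le T-10]+O(e^{-(2+c_1)T})+o_*(1).
\end{equation}

\emph{Step 1: from weak to uniform convergence.} Let $0<\lambda\le2$. Let $Y$ be continuous, have the symmetries of $Z$, and satisfy \eqref{e.mean}. Suppose that the integrals of $e^{\lambda T}Y$ against all the functions $\varphi_n(x)\psi(y)$ converge as $T\to\infty$. We claim that $e^{\lambda T}Y$ converges uniformly.

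Let $M(T)=1\vee\sup_{1\le S\le T}e^{\lambda S}\|Y(S,\cdot,\cdot)\|_\infty$. The modulus of $(H,D)$ is between $T-\iota-2$ and $T$, so $|Y(H,D)|\le CM(T)e^{-\lambda(T-\iota)}$. If $|y-y'|\le\delta$, then $\chi_y=\chi_{y'}$ unless there is a monochromatic arm from distance $\delta$ to distance $1/2$ around one of the marks. This event has probability at most $C\delta^c+o_*(1)$, and it is independent of the six-arm events behind \eqref{e.iota}. By \eqref{e.mean} and the symmetry between $x$ and $y$, we get
\[
e^{\lambda T}|Y(T,x,y)-Y(T,x',y')|\le C\delta^cM(T)+Ce^{-c_1T}\quad\text{if }|x-x'|,|y-y'|\le\delta .
\]
Suppose that $M$ is unbounded. Choose $T\to\infty$ along which $e^{\lambda T}Y/M(T)$ has sup norm $1$. By the Arzel\`a--Ascoli argument, a subsequence converges uniformly. Its limit has norm $1$ and is orthogonal to all the functions $\varphi_n(x)\psi(y)$, which is impossible. So $M$ is bounded. The same compactness argument, with uniqueness of the limit, now proves the claim.

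\emph{Step 2: the first term.} By Step 1 and Lemma~\ref{l.fourier}, $e^{5T/4}Z$ converges uniformly to the product of $\Psi(x)$ and a function of $y$. By symmetry, the limit is $c_0\Psi(x)\Psi(y)$. Let $Z_0=c_0e^{-5T/4}\Psi(x)\Psi(y)$.

\emph{Step 3: $Z_0$ satisfies \eqref{e.mean}.} Let $U(T,y)=\E[\chi_yu(H);\iota\le T-10]$. By Lemma~\ref{l.moduli}, $Z_0(H,D)=u(H)v(D)+O(e^{-9(T-\iota)/4})$. Since $c_1<1/4$,
\begin{equation}\label{e.U}
\E[\chi_yZ_0(H,D);\,\iota\le T-10]=e^{-5T/4}\Psi(x)\,U(T,y)+O(e^{-(2+c_1)T})+o_*(1).
\end{equation}
Apply this at some $T'>T$, and compare with \eqref{e.mean} for $Z$ at $T'$. By Step 2 and \eqref{e.iota}, replacing $Z$ by $Z_0$ on either side costs $o(e^{-5T'/4})$. Hence $U(T',y)$ is within $o(1)+o_*(1)$ of $c_0\Psi(y)$ as $T'\to\infty$. Since $u(H)\le Ce^{5\iota/4}$, \eqref{e.iota} also gives
\[
|U(T',y)-U(T,y)|\le Ce^{-(3/4+c_1)T}+o_*(1).
\]
Let the mesh tend to $0$, and then $T'\to\infty$. We obtain $U(T,y)=c_0\Psi(y)+O(e^{-(3/4+c_1)T})+o_*(1)$. With \eqref{e.U}, this is \eqref{e.mean} for $Z_0$.

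\emph{Step 4: the second term.} By Step 3 and Lemma~\ref{l.fourier}, Step 1 applies to $Y=Z-Z_0$ with $\lambda=2$. The limit $\Xi$ is orthogonal in $x$ to every $\varphi_n$ with $\sum n_j=0$. So its average over the rotations of $x$ vanishes. It is invariant under joint rotations, so its average over the rotations of $y$ vanishes too.
\end{proof}

\section{The effect of a local perturbation}\label{s.transfer}

\subsection{Transfer across one annulus}

Let $r\ge10$. On $\dense(r)$, the configuration $\xi=\omega\cap(\D_{2r}\setminus\D_r)$ determines the coloring of $\partial\D_{3r/2}$. The interfaces inside $\D_{3r/2}$ define a pairing $\Pi$ of the points where this coloring changes. We call $(\xi,\Pi)$ the \emph{closed datum} of $\omega$ at scale $r$.

Given $a\in[1,2]$, we can instead stop the interfaces when they hit $B_a$. Some points then remain unpaired. If there are at least four of them, we call $(\xi,\Pi)$ the \emph{open datum} of $\omega$. Otherwise there is no open datum.

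A \emph{closed state} is a finite signed measure on closed data whose $\xi$-marginal is zero. An \emph{open state} is any finite signed measure on open data. We write $\|\sigma\|$ for the total variation norm. Given a datum at scale $r$, sample $\omega\setminus\D_{2r}$ under $\Pro_p$. This determines the datum of the same kind at scale $Kr$, if there is one. We obtain a linear map $\mathsf T$ from states at scale $r$ to states at scale $Kr$, which does not increase the norm.

\begin{lem}\label{l.transfer}
There exist $C$ and a function $\vartheta(K)\to0$ such that the following holds. For each large $K$ there is $r_K$ such that, if $r_K\le r\le L(p)/r_K$, there are, for each kind of state, a linear form $\Lambda$ and numbers $m(F)$ with
\[
|\Lambda(\sigma)|\le C\|\sigma\|,\qquad|m(F)|\le CK^{-5/4},\qquad|\mathsf T\sigma(F)-\Lambda(\sigma)m(F)|\le CK^{-2}\|\sigma\|
\]
for all states $\sigma$ and all functions $|F|\le1$ of the datum at scale $Kr$. If $\sigma$ is rotation invariant, the last bound improves to $\vartheta(K)K^{-2}\|\sigma\|$.
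\end{lem}

\begin{proof}
Write $K=e^k$ and scale the plane by $1/r$. We write $o_*(1)$ for a term that tends to $0$ as $r\to\infty$ and $r/L(p)\to0$, for fixed $K$, uniformly in the datum and in $F$. Outside an event of probability $o_*(1)$, the cells meeting $\{5/2\le|z|\le3K\}$ are small and do not depend on $\xi$. They then coincide with the cells of a stationary process. We discard the exceptional event.

Peel outwards from $\D_3$ as in Subsection~\ref{ss.expansion}, which gives $\iota$ and $H$. Peel inwards in the same way: start from the cells not contained in $\D_{K/2}$, allow at stage $j$ the cells disjoint from $\D_{e^{-j}K/2}$, and fill the components that do not contain the origin. Let $\jmath\ge1$ be the first stage with at most four switches, and let $D$ be the remaining domain. Both $\iota$ and $\jmath$ satisfy \eqref{e.iota}. Up to stages $i$ and $j$ with $i+j\le k-10$, the two explorations use well separated regions, so they are independent up to $o_*(1)$. In particular, $G=\{\iota+\jmath\le k-10\}$ satisfies
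\[
\Pro[G^c]\le Ck\,K^{-2-c_1}+o_*(1).
\]
Note that $H$, $D$ and $G$ do not depend on $\Pi$. We claim that, on $G$,
\begin{equation}\label{e.factor}
F=F_0+\chi\,b\,\un_{\Four(H,D)} ,
\end{equation}
where $F_0$ does not depend on $\Pi$, $\chi\in\{0,1\}$ is determined by $\Pi$ and the inner exploration, and $|b|\le2$ is determined by the outer exploration. Here $F=0$ when there is no datum at scale $Kr$. We set $\chi=0$ (respectively $b=0$) if $H$ (respectively $D$) has fewer than four switches.

For closed data, the outer exploration leaves $F$ depending only on the way in which the switches of $D$ are paired inside $D$. There is no choice with fewer than four switches. With four, let $b$ be the value of $F$ when the two black arcs are connected, minus its value when they are not. Let $\chi$ indicate that the two black arcs of $\partial H$ are connected inside $H$. If at most two interfaces join $\partial H$ to $\partial D$, the pairing on $\partial D$ does not depend on $\Pi$. If four do, the black arcs of $\partial D$ are connected exactly when $\chi=1$. This proves \eqref{e.factor}.

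For open data, let $\chi$ indicate that all four switches of $H$ are joined to unpaired points. There is no datum at scale $Kr$ unless $\chi=1$ and $\Four(H,D)$ occurs. In that case the outer exploration determines the value $b$ of $F$. So \eqref{e.factor} holds with $F_0=0$.

In both cases $\E[F_0;G]$ integrates to zero against $\sigma$. Condition on the tiling and on both explorations. The colors in $D\setminus H$ are independent with parameter $p$, and these annuli form a bounded family. By Lemma~\ref{l.regular} and Corollary~\ref{c.Z}, the conditional probability of $\Four(H,D)$ is $Z(H,D)$, up to an error whose expectation is $o_*(1)$. Therefore
\[
\mathsf T\sigma(F)=\int\E[\chi\,b\,Z(H,D);G]\,d\sigma+\big(O(kK^{-2-c_1})+o_*(1)\big)\|\sigma\|,
\]
where we may take the two explorations to be independent. Insert \eqref{e.exp2} with $\varrho=6e^{\iota+\jmath}/K$, and set
\[
\Lambda(\sigma)=\int\E[\chi\,u(H);\iota\le k-10]\,d\sigma,\qquad m(F)=\E[b\,v(D);\jmath\le k-10].
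\]
Since $u(H)\le Ce^{5\iota/4}$ and $v(D)\le C(e^{\jmath}/K)^{5/4}$, the bounds on $\Lambda$ and $m$ follow from \eqref{e.iota}. Up to $o_*(1)\|\sigma\|$, the three terms of \eqref{e.exp2} contribute as follows.

The first gives $\Lambda(\sigma)m(F)$, up to
\[
C\|\sigma\|\sum_{i+j>k-10}e^{-(2+c_1)(i+j)}e^{5(i+j-k)/4}\le CkK^{-2-c_1}\|\sigma\|.
\]
The remainder gives $o(K^{-2})\|\sigma\|$ as $K\to\infty$, by dominated convergence, since $\sum_{i,j}e^{-c_1(i+j)}<\infty$. The term with $\Xi$ is at most $CK^{-2}\|\sigma\|$ for the same reason. If $\sigma$ is rotation invariant, so is the signed law of $(H,\chi,\iota)$. Rotating $H$ by $\phi$ preserves $\capa(H)$ and adds $\phi$ to $y(H)$, so this term then vanishes. It remains to choose $r_K$ so that the terms $o_*(1)$ are at most $K^{-3}$.
\end{proof}

\subsection{Iteration}

Call a family of states $(\sigma_r)$ \emph{consistent} if $\|\sigma_r\|\le C$ and $\|\sigma_{Kr}-\mathsf T\sigma_r\|\le Ce^{-cr^2}$ for all $K\ge2$.

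\begin{lem}\label{l.iterate}
Let $(\sigma_r)$ and $(\varsigma_r)$ be consistent families of the same kind, defined for $r\ge\rho$, where $\rho\ge10$. Suppose that $\|\varsigma_r\|\asymp r^{-5/4}$ for $C\rho\le r\le L(p)/C$. Then there is a number $k$ with $|k|\le C\rho^{5/4}$ such that
\[
\|\sigma_r-k\varsigma_r\|\le C(\rho/r)^\gamma\qquad(C\rho\le r\le L(p)),
\]
with $\gamma=3/2$. If all the states are rotation invariant, this holds with some $\gamma>2$.
\end{lem}

\begin{proof}
Let $r_i=K^ir_0$ with $r_0=r_K\rho$, as long as $r_{i+1}\le L(p)/r_K$. We may enlarge $r_K$. If there is no such scale, the statement is trivial with $k=0$. We index the states and the linear forms by $i$. Until $K$ is chosen, $c$ and $C$ do not depend on $K$.

Since $\|\varsigma_{i+1}\|\ge cK^{-5/4}\|\varsigma_i\|$, Lemma~\ref{l.transfer} gives $|\Lambda_i(\varsigma_i)|\ge c\|\varsigma_i\|$ for large $K$. Let
\[
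k_i=\frac{\Lambda_i(\sigma_i)}{\Lambda_i(\varsigma_i)},\qquad d_i=\|\sigma_i-k_i\varsigma_i\|.
\]
For every number $k$, we have $k_i-k=\Lambda_i(\sigma_i-k\varsigma_i)/\Lambda_i(\varsigma_i)$, and so
\begin{equation}\label{e.proj}
|k_i-k|\,\|\varsigma_i\|+d_i\le C\|\sigma_i-k\varsigma_i\|.
\end{equation}
In particular $|k_i|\le Cr_i^{5/4}$ and $d_0\le C$. The state $\sigma_i-k_i\varsigma_i$ is in the kernel of $\Lambda_i$. By Lemma~\ref{l.transfer}, and by \eqref{e.proj} at index $i+1$ with $k=k_i$,
\[
|k_{i+1}-k_i|\,\|\varsigma_{i+1}\|+d_{i+1}\le CK^{-2}d_i+Ce^{-cr_i^2}.
\]
In the invariant case, $CK^{-2}$ is replaced by $C\vartheta(K)K^{-2}$. Fix $K$ so large that this coefficient is at most $K^{-\gamma}/2$, with $\gamma=3/2$ in general and with some $\gamma>2$ in the invariant case. Then
\[
d_i\le C(\rho/r_i)^\gamma,\qquad|k_{i+1}-k_i|\le Cr_i^{5/4}(\rho/r_i)^\gamma .
\]
Let $k$ be the last of the $k_i$, or their limit if $L(p)=\infty$. Since $\gamma>5/4$, we get $|k-k_i|\,\|\varsigma_i\|\le C(\rho/r_i)^\gamma$. This proves the bound at the scales $r_i$. For other $r$, use consistency from the largest $r_i\le r/2$.
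\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key}]
Let $P_r$, $P_r^b$ and $P_r^w$ be the laws of the closed data of $\omega$, $\omega^{0,b}$ and $\omega^{0,w}$, restricted to $\dense(r)$. Then
\[
\sigma_r=2\big(pP_r^b+(1-p)P_r^w-P_r\big),\qquad\varsigma_r=P_r^b-P_r^w
\]
are consistent families of rotation-invariant closed states.

We first relate them to $A$. Center the construction at $x$, and condition on $\omega\setminus\D_{2r}(x)$. On $\dense(r)$, $\un_A$ is then a function of the closed datum. If $\dense(2r)$ holds, the conditioning determines whether $\Piv_{x,3r}(A)$ occurs. If it does not occur, this function is constant, and a closed state has total mass zero. Hence, for any bounded $\beta$,
\begin{equation}\label{e.states}
\begin{aligned}
|2\mu_x(A)-\beta\nu_x(A)|&\le\|\sigma_r-\beta\varsigma_r\|\,\Pro_p[\Piv_{x,3r}(A)]+Ce^{-cr^2},\\
|\nu_x(A)|&\le\|\varsigma_r\|\,\Pro_p[\Piv_{x,3r}(A)]+Ce^{-cr^2}.
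\end{aligned}
\end{equation}

Next we estimate $\|\varsigma_r\|$ for $r\le L(p)$. Let $j\ge0$ be the first integer for which $\dense(2^j)$ holds. The two pairings can differ only if four interfaces join $\partial\D_{2^{j+1}}$ to $\partial\D_{3r/2}$, which implies $\arm_4(2^{j+1},r)$. This event is contained in one of comparable probability that is independent of $\dense(2^{j-1})$. So
\[
\|\varsigma_r\|\le C\sum_{j\ge0}e^{-c4^j}(2^j/r)^{5/4}\le Cr^{-5/4}.
\]
With \eqref{e.states}, this proves \eqref{e.keynu}.

Conversely, Lemma 4.6 and Subsection 5.2 of \cite{V1} show that, if $10r\le L(p)$, then with probability at least $c\alpha_4(r)$ the square $B_1$ contains a point whose color is pivotal for $\cross(20r,10r)$. By Mecke's formula, some $x\in B_1$ satisfies $\nu_x(\cross(20r,10r))\ge cr^{-5/4}$. By \eqref{e.states}, $\|\varsigma_r\|\ge cr^{-5/4}$ for large $r$.

Lemma~\ref{l.iterate} with $\rho=10$ now gives a bounded $\beta(p)$ such that $\|\sigma_r-\beta(p)\varsigma_r\|\le Cr^{-2-c}$ for $C\le r\le L(p)$. This and \eqref{e.states} prove \eqref{e.key}; bounded values of $r$ are covered by \eqref{e.trivial}. At $p=1/2$, color reversal preserves $\sigma_r$ and changes the sign of $\varsigma_r$. So the bound also holds for $-\beta(1/2)$, and we may take $\beta(1/2)=0$.
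\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mix}]
For $r\ge\rho$, let $\sigma_r$ be the image of $f\,d\Pro_{1/2}$ under the open datum with inner box $B_a$. Let $\varsigma_r$ be the image of $\Pro_{1/2}$ under the open datum with inner box $B_1$. These families are consistent by the Cauchy--Schwarz inequality, and $\|\varsigma_r\|\asymp r^{-5/4}$ for large $r$ by \eqref{e.orders}.

Take $r=R/3$. On $\dense(r)$, the indicators of $\arm_4(a,R)$ and $\arm_4(1,R)$ are the same function of the corresponding open datum and of $\omega\setminus\D_{2r}$: at least four of the interfaces issued from the unpaired points must reach $\partial B_R$. Lemma~\ref{l.iterate} gives the result for $R\ge C\rho$. For smaller $R$ it follows from $|k|\le C\rho^{5/4}$.
\end{proof}

\end{document}
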